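\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{bibrmk}{Bibliographical remark}
\numberwithin{equation}{section}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}

\title{The Interface of the Inhomogeneous Quantum Ising Model and the $\SLE_{16/3}$: a Necessary and Sufficient Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
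We determine exactly which positive couplings make the FK interface of the 1D quantum Ising model converge to $\SLE_{16/3}$. To do so, we prove that the FK-Ising interface converges to $\SLE_{16/3}$ on s-embeddings whose origami maps tend to zero, or to a maximal surface, with no assumption on angles, on ratios of lengths or on the speed of convergence.
\end{abstract}

\tableofcontents

\section{Introduction}

The quantum Ising model on $\mathbb Z$ with fields $\lambda_k>0$ and couplings $\mu_k>0$ has the Hamiltonian
\begin{equation}\label{ham}
\mathbf H=-\sum_k\mu_k\,\sigma^{(3)}_k\sigma^{(3)}_{k+1}-\sum_k\lambda_k\,\sigma^{(1)}_k,
\end{equation}
where $\sigma^{(1)}$ and $\sigma^{(3)}$ are Pauli matrices. Its FK-representation is a percolation model in space-time. Each site carries a vertical line, which is cut at \emph{death points} of intensity $\lambda_k$ and joined to the next line by \emph{bridges} of intensity $2\mu_k$. Configurations are weighted by $2$ to the number of clusters. In a domain with one wired and one free boundary arc, an interface runs between the two marked points.

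Li \cite{Li19} proved that this interface converges to $\SLE_{16/3}$ when all the $\lambda_k$ and $\mu_k$ are equal. For other couplings, the physics literature predicts several behaviours. Luck \cite{Luc93} argued that a chain stays in the Ising class if the partial sums of $\log(\lambda_k/\mu_k)$ are bounded, as for the Fibonacci chain, and leaves it if they fluctuate like a power. Hoyos, Laflorencie, Vieira and Vojta \cite{HLVV11} found that random chains with $\lambda_k=\mu_k$ stay in the Ising class only up to some strength of disorder.

We give the exact criterion. Define positive weights $\alpha_k,\beta_k$ by
\begin{equation}\label{weights}
\alpha_k\beta_k=\frac1{4\lambda_k^2},\qquad \alpha_k\beta_{k+1}=\frac1{4\mu_k^2}.
\end{equation}
They are unique up to the change $(\alpha,\beta)\mapsto(c\alpha,\beta/c)$. The following is an informal version of Theorem \ref{main}.

\begin{thm*}
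Consider a sequence of chains with sites at points $x_k$ whose spacing tends to zero. The interfaces converge to $\SLE_{16/3}$ in all Dobrushin domains if and only if, for a suitable choice of $c$, both measures $\sum_k\alpha_k\delta_{x_k}$ and $\sum_k\beta_k\delta_{x_k}$ converge to the Lebesgue measure.
\end{thm*}

The couplings need not be bounded above or below. Li's theorem is the case $x_k=k\delta$, $\alpha_k=\beta_k=\delta$.

\bigskip

The sufficiency follows from a result on the classical model. Smirnov's work \cite{Smi10} led to the convergence to $\SLE_{16/3}$ on the square lattice and on isoradial graphs with angles bounded below \cite{CS12,CDHKS14}. Chelkak \cite{Che24} introduced \emph{s-embeddings}, which draw a weighted planar graph as a tiling by tangential quadrilaterals together with a real function $Q$, the origami map. He proved the convergence when all lengths are comparable to $\delta$, all angles are bounded below and $Q=O(\delta)$. Park \cite{Par25} extended this to $Q=\vartheta+O(\delta)$, where $\vartheta$ is a maximal surface, under the same assumptions on lengths and angles. Mahfouf treated weakly random square lattices \cite{Mah25}. He also proved crossing estimates \cite{Mah23} under a Lipschitz condition on $Q$ and a condition, called \textsc{Exp-Fat}, which limits the number of very thin tiles. Chelkak and Wei \cite[Remark 1.1]{CW26} describe these two conditions as the widest setting in which the existing discrete complex analysis applies directly.

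A general chain is a limit of infinitely thin tiles, and our criterion provides no rate for $Q$. We therefore need a theorem free of all these assumptions. Theorem \ref{semb} states that, as the mesh tends to zero, the mere convergence $Q\to\vartheta$ is enough. In particular, the bounded angle condition can be removed from the theorem on isoradial graphs.

The usual proof shows that the fermionic observable converges. We never estimate the observable. Instead, we compare the primitive of its square with primitives of auxiliary s-holomorphic functions, which we construct so that they are bounded. The paper is organized as follows.
\begin{itemize}
\item Section \ref{prem} defines the models and states the two theorems.
\item Section \ref{dca} constructs the auxiliary functions and finds their limits by compensated compactness. This is the main new input.
\item Section \ref{obs} studies the observable in domains with four boundary arcs.
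\item Section \ref{cvg} computes the limit of crossing probabilities and deduces the convergence of the interface.
\item Section \ref{chain} proves both directions of the criterion and gives examples.
\end{itemize}

\begin{bibrmk}
The observable and the primitive of its square are due to Smirnov \cite{Smi10}. Lemma \ref{comp} is a variant of the comparison principle \cite[Proposition 2.11]{Che24}, which goes back to an observation of Park. We use it as monotonicity is used in the method of Barles and Souganidis \cite{BS91}. The averaging property in Section \ref{ident} is that of the reversed walk on a T-graph \cite{CLR23}. The crossing formula was found in \cite{CS12}; see also \cite{Izy15}. Layered s-embeddings appear in \cite{CHM24}. Correlations of the homogeneous chain are treated in \cite{LM21}. In other directions, the preprints \cite{OAI1,OAI2} treat the square lattice with other cluster weights and with weak two-dimensional disorder. We do not use them.
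\end{bibrmk}

\section{Preliminaries}\label{prem}

\subsection{The quantum Ising model}

For each $n$, we are given an increasing sequence $(x_k)_{k\in\mathbb Z}$, unbounded on both sides, and positive numbers $\lambda_k,\mu_k$. Their dependence on $n$ is implicit. We assume that the gaps between the $x_k$ tend to zero, uniformly on compact sets, as $n\to\infty$. The \emph{primal lines} are $\{x_k\}\times\R$, and the \emph{dual lines} lie halfway between them.

As in \cite{Li19}, a semi-discrete Dobrushin domain is bounded by a primal path (the wired arc), a dual path (the free arc) and two marked mid-edges. Its FK measure has density proportional to $2^{\#\mathrm{clusters}}$ with respect to the Poisson processes of death points and bridges, the wired arc being connected. The interface separates the cluster of the wired arc from the dual cluster of the free arc. We use the FKG inequality, the domain Markov property, the comparison of boundary conditions and planar duality; see \cite{BG09,DLM18}. The dual model is the chain on the dual lines, with fields $\mu_k$ and couplings $\lambda_{k+1}$.

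Domains $D_n$ \emph{approximate} a Jordan domain $(\Omega,a,b)$, with $a\ne b$ on $\partial\Omega$, if their boundaries are Jordan curves converging uniformly to $\partial\Omega$ and their marked points converge to $a$ and $b$. Either arc may be wired. Curves are compared in the uniform metric modulo increasing reparametrization.

\subsection{S-embeddings}

An \emph{s-embedding} is a locally finite, side-to-side tiling of a planar region by non-degenerate simple quadrilaterals, called \emph{quads}, with two properties. The vertices of each quad are alternately \emph{primal} and \emph{dual}. Its four inner bisectors meet at an interior point, the \emph{centre}. Quads need not be convex.

The two \emph{diagonals} of a quad are drawn through its centre, and the primal diagonals are the edges of our graph. If $\phi^\bullet_0,\phi^\bullet_1$ and $\phi^\circ_0,\phi^\circ_1$ are the half-angles of a quad $q$ at its primal and dual vertices, we define $\theta_q\in(0,\pi/2)$ and $p_q$ by
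\begin{equation}\label{theta}
\tan^2\theta_q=\frac{\sin\phi_0^\bullet\sin\phi_1^\bullet}{\sin\phi_0^\circ\sin\phi_1^\circ},\qquad
p_q=\frac{2\tan(\theta_q/2)}{1+\tan(\theta_q/2)}.
\end{equation}
The FK-Ising weight of a configuration is $2^{\#\mathrm{clusters}}\prod_{q\text{ open}}p_q/(1-p_q)$. Exchanging primal and dual vertices gives the dual model.

For a side $c$, let $e_c\in\C$ be the unit vector along $c$ from its dual end to its primal end, and fix a square root $\xi_c$ of $e_c$. The centre splits each quad into four triangles, one on each side. The \emph{origami map} $Q$ is the continuous function with gradient $e_c$ on the triangles based on $c$. It is defined up to an additive constant.

A \emph{tile} is a quad, or half of a quad cut along a diagonal. A \emph{discrete domain} is a simply connected domain made of finitely many tiles. Its boundary consists alternately of \emph{wired arcs} of primal diagonals and \emph{free arcs} of dual diagonals, separated by single marked sides. Slits are allowed, and boundary points are understood as prime ends. With one wired arc it is a \emph{Dobrushin domain}, and with two it is a \emph{discrete rectangle}. Each wired arc is contracted to its own vertex in the FK measure. The interface is drawn as a simple curve which crosses sides at their midpoints.

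\subsection{Main results}

We fix the constant $c$ in the weights \eqref{weights} by requiring $\sum_{|x_k|\le1}\alpha_k=\sum_{|x_k|\le1}\beta_k$, and put
\[
m_n^\alpha=\sum_k\alpha_k\delta_{x_k},\qquad m_n^\beta=\sum_k\beta_k\delta_{x_k}.
\]

\begin{thm}\label{main}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] Both $m_n^\alpha$ and $m_n^\beta$ converge vaguely to the Lebesgue measure.
\item[(ii)] For every Jordan domain $(\Omega,a,b)$ and all semi-discrete Dobrushin domains approximating it, the interfaces converge in law to chordal $\SLE_{16/3}$ in $\Omega$ from $a$ to $b$.
\item[(iii)] Statement (ii) holds for rectangles parallel to the axes, with $a$ and $b$ at corners.
\end{enumerate}
\end{thm}

For the second theorem, let $U\subset\C$ be a simply connected domain. Let $\vartheta:U\to\R$ be smooth, with $|\nabla\vartheta|<1$, and \emph{maximal}: its graph has zero mean curvature in the Minkowski space $\R^{2,1}$. We give $U$ the conformal structure of the metric $|dz|^2-d\vartheta^2$. The main example is $\vartheta=0$, with the usual structure.

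\begin{thm}\label{semb}
Consider a sequence of s-embeddings. Assume that each compact subset of $U$ is eventually covered, that the maximal diameter of the quads meeting it tends to zero, and that $Q_n\to\vartheta$ uniformly on it.

Let $(D_n,a_n,b_n)$ be Dobrushin domains in a fixed compact subset of $U$, with interfaces $\gamma_n$. Assume that conformal maps $\Phi_n:(\HH,0,\infty)\to(D_n,a_n,b_n)$ converge locally uniformly to a non-constant map. Then $\Phi_n^{-1}(\gamma_n)$ converges in law to chordal $\SLE_{16/3}$, for the uniform metric induced by the spherical distance. If the $D_n$ approximate a Jordan domain $(\Omega,a,b)$, then $\gamma_n$ converges in law to $\SLE_{16/3}$ in $(\Omega,a,b)$.
\end{thm}

On a rhombic tiling of side $\delta$, one may normalize $0\le Q\le\delta$. So Theorem \ref{semb} applies to all critical isoradial graphs, whatever their angles. We obtain no rate of convergence, and we prove a converse only for chains.

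The assumptions of Theorem \ref{semb} on the s-embeddings are in force in Sections \ref{dca} to \ref{cvg}.

\section{Complex analysis on s-embeddings}\label{dca}

\subsection{S-holomorphicity}

A complex function $F$ on quads is \emph{s-holomorphic} if $\Re(\xi_cF(q))=\Re(\xi_cF(q'))$ whenever $q$ and $q'$ share a side $c$. Such functions form a real vector space containing the constants. We associate with $F$ the real function $X(c)=|c|^{1/2}\Re(\xi_cF(q))$ on sides, where $|c|$ is the length of $c$.

Let $c,c'$ be two sides of a quad meeting at a vertex. Rotate $e_c$ to $e_{c'}$ through the angle of the quad at this vertex, and continue the square root $\xi_c$. The result is $\varepsilon(c,c')\xi_{c'}$ with $\varepsilon(c,c')=\pm1$. The product of these signs around any vertex or any quad is $-1$. We call $\varepsilon(c,c')X(c')$ the value at $c'$ \emph{transported} to $c$.

By \cite[Proposition 2.5]{Che24}, a real function $X$ comes from an s-holomorphic $F$ if and only if, for each side $c$ of each quad $q$,
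\begin{equation}\label{prop}
X(c)=\varepsilon(c,c')\cos\theta_q\,X(c')+\varepsilon(c,c'')\sin\theta_q\,X(c'').
\end{equation}
Here $c'$ and $c''$ are the sides of $q$ sharing the primal and the dual end of $c$, respectively. For a solution $X$, one can define $H$ on vertices by
\begin{equation}\label{H}
H(v^\bullet)-H(v^\circ)=X(c)^2\qquad\text{for each side }c=(v^\circ v^\bullet).
\end{equation}
Let $v$ be a primal vertex of $q$ and $w$ the opposite vertex. If $X_1,X_2$ are the values on the two sides of $q$ at $v$, transported to one of them, then \eqref{prop} gives
\begin{equation}\label{diag}
H(w)-H(v)=\frac{\cos^2\theta_q\,(X_1^2+X_2^2)-2\cos\theta_q\,X_1X_2}{\sin^2\theta_q}.
\end{equation}
If $v$ is dual, the same formula gives $H(v)-H(w)$, with sine and cosine exchanged.

We regard $F$ as a function on the plane which is constant on quads, and $e,\xi$ as functions which are constant on triangles. On a triangle, use coordinates with $dz=e(ds+i\,dt)$, so that $dQ=ds$, and write $\xi F=F_1+iF_2$. Then
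\begin{align}
F\,dz+\bar F\,dQ&=\xi\,\big(2F_1\,ds+(iF_1-F_2)\,dt\big),\label{dI}\\
\tfrac12\big(\Re(F^2dz)+|F|^2dQ\big)&=F_1^2\,ds-F_1F_2\,dt.\label{dH}
\end{align}
The tangential components match across sides, so both forms are closed. Let $I_F$ and $H_F$ be their primitives. At vertices, $H_F$ satisfies \eqref{H}. By \eqref{dI}, the Jacobian determinant of $I_F$ is $2F_1^2\ge0$.

We also need the continuous counterpart, which is taken from \cite[Section 2.7]{Che24}. Let $\zeta$ be an orientation-preserving conformal coordinate on $U$. Maximality means that $z$ and $\vartheta$ are harmonic functions of $\zeta$. So there are holomorphic $\psi_1,\psi_2$ with $|\psi_1|>|\psi_2|$ and
\[
\partial_\zeta z=\psi_1^2,\qquad\partial_\zeta\bar z=\psi_2^2,\qquad\partial_\zeta\vartheta=\psi_1\psi_2 .
\]
For a bounded function $f$, put $\hat f=f\psi_1+\bar f\psi_2$. Then
\begin{equation}\label{cont}
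f\,dz+\bar f\,d\vartheta=\psi_1\hat f\,d\zeta+\overline{\psi_2\hat f}\,d\bar\zeta,\qquad
\Re(f^2dz)+|f|^2d\vartheta=\Re(\hat f^{\,2}d\zeta).
\end{equation}
Since $|\psi_1|>|\psi_2|$, the first form is closed if and only if $\hat f$ is holomorphic in $\zeta$.

\subsection{Compensated compactness}

We write $\wto$ for weak-$*$ convergence in $L^\infty$. Recall that if uniformly Lipschitz planar maps converge uniformly, then their Jacobian determinants converge in this sense; see for instance \cite{Tar79}.

\begin{prop}\label{cc}
Let $O\Subset U$ be a square. Let $F_n$ be uniformly bounded, and s-holomorphic on each compact subset of $O$ for $n$ large. Along a subsequence, there is a bounded $f$ with $\hat f$ holomorphic such that $G_n=F_n-f$ satisfies
\[
G_n\wto0,\qquad e_nG_n\wto0,\qquad e_n\bar G_n\wto0 .
\]
Moreover, up to additive constants, $H_{F_n}\to\frac12\Re\int\hat f^{\,2}d\zeta$ locally uniformly in $O$.
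\end{prop}

\begin{proof}
Along a subsequence, the normalized Lipschitz maps $I_{F_n}$ converge locally uniformly to a map $I$. For $E\in\C$, put $A(E)=E\,dz+\bar E\,d\vartheta$. Applying the weak continuity of Jacobians to $I_{F_n-E}$ gives
\begin{equation}\label{jac}
2\big(\Re\xi_n(F_n-E)\big)^2\wto\det\big(dI-A(E)\big).
\end{equation}
Hence, at almost every point, $\det(dI-A(E))\ge0$ for all $E$.

At a given point, $\det A(E)\ge(1-|\nabla\vartheta|)|E|^2$. So the matrices $A(E)$ form a plane on which the quadratic form $\det$ is positive definite. This form has signature $(2,2)$ on $2\times2$ matrices, so it is negative definite on the orthogonal plane. Decompose $dI=A(f)+N$ accordingly. Taking $E=f$ gives $\det N\ge0$, so $N=0$. Thus $A(f)=dI$ is closed, $\hat f$ is holomorphic and $f$ is smooth.

The right side of \eqref{jac} is now $O(|f-E|^2)$. Cover a compact set by small squares and take $E$ to be a value of $f$ in each. This shows that $\Re(\xi_nG_n)\to0$ in $L^2_{\rm loc}$, or equivalently
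\[
G_n+\bar e_n\bar G_n\to0\quad\text{in }L^2_{\rm loc}.
\]
On the other hand, $G_n\,dz+\bar G_n\,dQ_n=dI_{F_n}-f\,dz-\bar f\,dQ_n\wto0$. The $dz$ and $d\bar z$ components of this relation are
\[
G_n+\tfrac12\bar e_n\bar G_n\wto0,\qquad e_n\bar G_n\wto0 .
\]
The three weak limits follow.

Finally, expand the left side of \eqref{dH} with $F_n=f+G_n$. The term quadratic in $G_n$ tends to zero in $L^2_{\rm loc}$, because the right side of \eqref{dH} bounds it by $|G_n|\,|\Re(\xi_nG_n)|$. The linear term tends to zero weakly. The remaining term tends weakly to $\frac12\Re(\hat f^{\,2}d\zeta)$ by \eqref{cont}. As the $H_{F_n}$ are uniformly Lipschitz, they converge locally uniformly.
\end{proof}

\subsection{A bounded approximation of the identity map}\label{ident}

To use Proposition \ref{cc}, we need bounded s-holomorphic functions with a non-constant limit. We obtain them by mapping a square onto a rectangle whose dimensions are left free.

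\begin{prop}\label{id}
Let $R=(0,1)^2$, and assume that $\vartheta=0$ near $\bar R$ and that no side is horizontal. Let $C_n$ be simple cycles of sides converging uniformly to $\partial R$. There are s-holomorphic functions $F_n$ on the quads inside $C_n$, with $|F_n|\le\sqrt2$, whose only possible weak limit points in $R$ are $z$ and $-z$.
\end{prop}

Such cycles exist: follow $\partial R$ along the quads that it meets and erase the small loops. Steps 1 and 2 below do not use the assumption on $\vartheta$.

\begin{proof}
\emph{Step 1: a linear problem.} We drop the index $n$. Let $N$ be the number of sides of $C$. If there are $M$ quads inside $C$, they share $2M-N/2$ sides. So the s-holomorphic functions form a space of real dimension at least $N/2$.

Cut $C$ at four vertices, the \emph{junctions}, into arcs approximating the left, right, bottom and top of $R$. Introduce two more real unknowns $w_1,w_2$, and attach to these four arcs the lines
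\[
\{\Re=0\},\quad\{\Re=w_1\},\quad\{\Im=0\},\quad\{\Im=w_2\}.
\]
Let $L_c$ be the line attached to a side $c$ of $C$. Across any side $c$, the increment of $F$ lies in the direction $\ell_c=i\bar\xi_c\R$. This direction is neither horizontal nor vertical, since $e_c\ne\pm1$. If $c\in C$ belongs to the inner quad $q$, let $F_c$ be the intersection of $L_c$ with $F(q)+\ell_c$.

We attach a closed polygon $\Pi_v$ to each vertex $v$ inside or on $C$. Let $q_1,\dots,q_k$ be the inner quads at $v$, in counterclockwise order.
\begin{itemize}
\item If $v$ is inside $C$, then $\Pi_v$ runs through $F(q_1),\dots,F(q_k)$.
\item If $v\in C$, let $c$ and $c'$ be the sides of $C$ preceding $q_1$ and following $q_k$. Then $\Pi_v$ runs through $F_c,F(q_1),\dots,F(q_k),F_{c'}$ and returns along $L_c$. At a junction, it returns along $L_{c'}$ and then $L_c$.
\end{itemize}
Each edge of $\Pi_v$, even of length zero, has a prescribed unoriented direction. Pass from each direction to the next by a clockwise rotation of angle in $(0,\pi)$, and let $m_v\pi$ be the total \emph{turning}. The rotation at $F(q_j)$ is half the angle of $q_j$ at $v$. So $m_v=1$ inside $C$.

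We sum the turnings over $v\in C$. The half-angles contribute $(N-2)\pi/2$. Each point $F_c$ occurs in two polygons, with rotations adding up to $\pi$. Each junction contributes a further $\pi/2$. Therefore
\[
\sum_{v\in C}(m_v-1)=N/2+1 .
\]
For $v\in C$, the polygon $\Pi_v$ has one edge on $L_c$, and its direction turns past that of $L_c$ at exactly $m_v-1$ vertices. \emph{We require these vertices to lie on $L_c$.} This imposes $N/2+1$ homogeneous linear conditions on $(F,w_1,w_2)$, which ranges over a space of dimension at least $N/2+2$. Fix a non-zero solution.

\emph{Step 2: the solution is bounded.} We treat polygons as $1$-chains. By the conditions just imposed, each $\Pi_v$ is a sum of $m_v$ closed polygons of turning $\pi$, obtained by adding segments of $L_c$. A polygon of turning $\pi$ with at most two edges is a point. One with at least three edges is a sum of triangles of turning $\pi$ whose directions are among its own: extend the first and third edges until they meet, and use induction. A triangle of turning $\pi$ is either a point or non-degenerate and counterclockwise.

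In the sum of all the $\Pi_v$, the edges with directions $\ell_c$ cancel in pairs. What remains is carried by the four lines. Its winding number therefore vanishes outside the closed rectangle $K$ that they bound. As all the triangles have non-negative winding numbers, the non-degenerate ones lie in $K$.

The edges of a polygon of turning $\pi$ have distinct directions, so each is a sum of edges of its triangles. Hence every edge with a direction $\ell_c$ has length zero or lies in $K$. These edges connect all the points $F(q)$ and $F_c$. If one of the points lay outside $K$, they would all coincide, and would lie on all four lines, which is absurd.

So $F$ takes its values in $K$. In particular $(w_1,w_2)\neq0$, and we normalize $\max(|w_1|,|w_2|)=1$.

\emph{Step 3: boundary values.} Pass to a subsequence along which $w_1,w_2$ converge, have constant signs, and Proposition \ref{cc} applies. Then $F_n\wto f$ with $f$ holomorphic in $R$. We keep the notation $w_1,w_2$ for the limits. We claim that $\Re f\to0$ on the open left side of $R$.

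Let $u_n=|\Re F_n|$ inside $C_n$ and $u_n=0$ outside. Note that $\Re F_n$ has a constant sign. Put $k_c=\cot(\frac12\arg e_c)$, with $\arg e_c\in(0,2\pi)$. Across $c$, the increment of $\Im F_n$ is $k_c$ times that of $\Re F_n$. For a quad $q$ at $v$, put $\kappa(v,q)=k_{c}-k_{c'}$, where $c,c'$ are its sides at $v$ in counterclockwise order around $v$. These numbers sum to zero around $v$. They are positive except for one quad $q(v)$, the one in which $e$ turns past $1$, that is, in which $\ell$ turns past the vertical. Near a point of the open left side, every vertex $v$ satisfies
\begin{equation}\label{sub}
\sum_{q\ni v}\kappa(v,q)\,u_n(q)\ge0 .
\end{equation}
Indeed, if $v$ is inside $C_n$, the sum vanishes because the increments of $\Im F_n$ around $v$ add up to zero. Otherwise $u_n(q(v))=0$, either because $q(v)$ is outside $C_n$ or by the conditions of Step 1.

Let $\chi\ge0$ be smooth and supported near that point. Write $z=x+iy$ and $\tilde\chi=\chi(x-Q_n,y)$. Along a side $c$ one has
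\[
k_c\,d(x-Q_n)=-dy,\qquad k_c\,dy=d(x+Q_n).
\]
With the derivatives of $\chi$ evaluated at $(x-Q_n,y)$, Stokes' formula gives
\begin{align*}
\sum_{v\in q}\kappa(v,q)\tilde\chi(v)&=-\oint_{\partial q}k\,d\tilde\chi=\oint_{\partial q}\chi_x\,dy-\chi_y\,d(x+Q_n)\\
&=\int_q\big[(1-\Re e_n)\chi_{xx}-2\Im e_n\,\chi_{xy}+(1+\Re e_n)\chi_{yy}\big]\,dx\,dy .
\end{align*}
Multiply \eqref{sub} by $\tilde\chi(v)$ and sum over $v$. Since $e_n\wto0$, Proposition \ref{cc} gives $u_n\wto|\Re f|\mathbf 1_R$ and $u_ne_n\wto0$. We obtain $\int_R|\Re f|\,\Delta\chi\ge0$.

So $|\Re f|\mathbf 1_R$ is subharmonic across the left side. Its upper semicontinuous version vanishes to the left of this side. By the mean value inequality, its value at a point of the side is at most half of itself, hence zero. This proves the claim.

The same argument, applied to $|\Re F_n-w_1|$, shows that $\Re f\to w_1$ on the right side. Rotating the plane by $\pi$ multiplies $F_n$ by $\pm i$, so we also get $\Im f\to0$ on the bottom and $\Im f\to w_2$ on the top. By reflection in the horizontal sides, $\Re f-w_1x$ extends to a bounded harmonic function in a vertical strip, with zero boundary values. Thus $f=w_1z$ and $w_2=w_1=\pm1$.
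\end{proof}

\subsection{Test functions}

\begin{prop}\label{test}
Let $z_0\in U$, and let $h_0$ be harmonic in $\zeta$ near $z_0$, with $\nabla h_0(z_0)\ne0$. Every subsequence has a further subsequence along which there are s-holomorphic functions $F_n$, in a fixed neighbourhood of $z_0$, such that $H_{F_n}$ converges uniformly to a harmonic function agreeing with $h_0$ to second order at $z_0$.
\end{prop}

\begin{proof}
By Proposition \ref{cc}, it suffices to show that the pairs $(\hat f(z_0),\partial_\zeta\hat f(z_0))$, for weak limits $f$ of bounded s-holomorphic functions, span $\C^2$ over $\R$.

A Lorentz boost of $(z,Q_n)$ gives an s-embedding of the same weighted graph, with the same solutions of \eqref{prop} up to the choice of the signs of the $\xi_c$ \cite[Remark 1.2]{Che24}. The tiles do not overlap near $z_0$, since the map $(x,y)\mapsto(x\cosh t+Q_n\sinh t,y)$ is increasing in $x$. The boost preserves the conformal structure of the limit surface. We may thus assume that $\nabla\vartheta(z_0)=0$, so that $\psi_2(z_0)=0$, and normalize $\psi_1(z_0)=1$. A constant $E$ then gives the pair $(E,O(|E|))$.

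Suppose first that no side is horizontal. Apply Steps 1 and 2 above in the square of side $r=1/m$ centred at $z_0$. By a diagonal extraction, the resulting functions have weak limits $f_r$ for all large $m$. Rescale this square to $R$. Since $\vartheta-\vartheta(z_0)=O(r^2)$ on it, Proposition \ref{id} applies to the rescaled embeddings with indices $n=n(r)$ growing fast enough. Hence the rescaled $f_r$ converge weakly to $\pm z$ along a subsequence of $r\to0$. The functions $\hat f_r$ are bounded and holomorphic, so $\hat f_r(z_0)=O(1)$ and $r\,\partial_\zeta\hat f_r(z_0)\to\pm1$.

For all but countably many $t$, no side is horizontal after rotating the plane by $t$. The rotation multiplies $\xi$ by $e^{it/2}$, so the same construction gives $r\,\partial_\zeta\hat f_r(z_0)\to\pm e^{3it/2}$. Take two admissible values of $t$ for which these limits are independent over $\R$. For small $r$, the two pairs so obtained and those of the constants span $\C^2$.
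\end{proof}

\section{The observable in a discrete rectangle}\label{obs}

\subsection{Definition and local relations}

Let $D$ be a discrete rectangle with wired arcs $A$ and $I$, and put $p=\PP(A\leftrightarrow I)$. Let $a,b$ be the marked sides at the ends of $A$, and $c_1,c_2$ those at the ends of $I$. Join $c_1$ to $c_2$ by an extra arc outside $D$, behind $I$. The loop representation then consists of a path $\gamma$ from $a$ to $b$ and of loops. By Euler's formula, its weight is proportional to
\[
\sqrt2^{\,\#\mathrm{loops}}\prod_{q\text{ open}}x_q,\qquad x_q=\frac{p_q}{\sqrt2(1-p_q)}=\frac{\sqrt2\tan(\theta_q/2)}{1-\tan(\theta_q/2)} .
\]

The \emph{sign} of a path is the product of the $\varepsilon(c,c')$ along it. If paths cross sides perpendicularly, this sign records the continuation of the square root of the tangent vector. So a simple loop in $D$ has sign $-1$, and all simple paths in $D$ from $c_1$ to $c_2$ have the same sign. We give the opposite sign to the extra arc, so that all loops have sign $-1$. The observable is
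\[
X(c)=\E\big[\mathbf 1_{c\in\gamma}\operatorname{sign}(\gamma\text{ from }a\text{ to }c)\big].
\]

\begin{prop}\label{rel}
The function $X$ satisfies \eqref{prop} in each whole quad of $D$, and its two transported values agree in each half-quad. The function $H$ given by \eqref{H} can be normalized to equal $0$ on both free arcs, $1$ on $A$ and $p^2$ on $I$.
\end{prop}

\begin{proof}
The claim on half-quads is clear, since $\gamma$ crosses both sides of a half-quad or neither. For a whole quad $q$, pair the configurations which differ only at $q$. If $\gamma$ visits $q$, it does so once in one configuration of the pair and twice in the other, which has one loop fewer. Let $c$ be the side of first entry, $c'$ and $c''$ as in \eqref{prop}, and $\tilde c$ the fourth side. Transport all values to $c$, going through $c'$ for $\tilde c$. The contribution of the pair to the values at $(c,c',c'',\tilde c)$ is proportional to
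\[
(\sqrt2+x_q,\ \sqrt2+x_q,\ x_q,\ x_q)\qquad\text{or}\qquad(1+\sqrt2x_q,\ 1,\ 1+\sqrt2x_q,\ -1),
\]
according to whether the single visit occurs with $q$ closed or open. Both vectors satisfy \eqref{prop}, because $\tan(\theta_q/2)=x_q/(\sqrt2+x_q)$.

So $H$ is well defined, and it takes equal values at the two ends of each boundary diagonal. Finally, $|X(a)|=|X(b)|=1$ and $|X(c_1)|=|X(c_2)|=p$, since $\gamma$ uses the extra arc exactly when $A\leftrightarrow I$.
\end{proof}

\subsection{Comparison principle}

Call an interior vertex of $D$ \emph{regular} unless it is a dual vertex of a half-quad. An interior vertex $v$ which is not regular is joined by a side to a vertex $w$ of a wired arc, and then $H(v)\le H(w)$.

\begin{lem}\label{comp}
Let $v$ be regular, and let $F$ be s-holomorphic on the quads around $v$. Then some other vertex $w$ of a tile of $D$ at $v$ satisfies
\[
H(w)-H(v)\ge H_F(w)-H_F(v).
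\]
\end{lem}

\begin{proof}
Let $Y$ be the function on sides associated with $F$. Suppose that $v$ is primal. If $|X(c)|\le|Y(c)|$ for a side $c$ at $v$, let $w$ be its other end. Otherwise $|X|>|Y|$ on all sides at $v$. The product of the signs around $v$ is $-1$, so the transported values of $X$ change sign in some tile, which must be a whole quad. In this quad, \eqref{diag} is at least as large for $X$ as for $Y$, and we let $w$ be the opposite vertex.

Suppose that $v$ is dual. If $|X(c)|\ge|Y(c)|$ for a side $c$ at $v$, let $w$ be its other end. Otherwise $Y$ changes sign in some quad at $v$. This quad is whole in $D$ because $v$ is regular, and the dual form of \eqref{diag} gives the result.
\end{proof}

For distinct vertices $v,w$ of a quad, $H_{F+E}(w)-H_{F+E}(v)$ is a non-constant polynomial in $(\Re E,\Im E)$. By adding an arbitrarily small generic constant to $F$, we can therefore make the inequality of Lemma \ref{comp} strict at all regular vertices where it applies.

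Taking $F=E$ and letting $E\to0$ yields a \emph{maximum principle}: on any set $S$ of interior vertices, $H$ is at most its maximum over the vertices outside $S$ which share a tile with a vertex of $S$. In particular $H\le1$.

\begin{lem}\label{up}
If $p>0$, there is a primal path from $I$ to $A$ along which $H\ge p^2$.
\end{lem}

\begin{proof}
Follow the sides incident to $I$ from $c_1$ to $c_2$. By the choice of sign of the extra arc, the transported values of $X$ go from $\pm p$ to $\mp p$. So, up to a global sign, $X_1>0\ge X_2$ on two consecutive sides. They lie in a whole quad and meet at a vertex of $I$. By \eqref{diag}, $H$ is strictly larger at the opposite vertex $w$, and so $X$ does not vanish on all sides at $w$. If $w$ is interior, the sign change around $w$ allows us to repeat the argument. We obtain a path along which $H$ strictly increases, and it can only end on $A$.
\end{proof}

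\section{Convergence theorem}\label{cvg}

In this section, we use $\zeta$ as the coordinate on $U$, and the spherical distance on $\HH$. All domains lie in a fixed compact subset of $U$.

We use two classical facts about conformal maps $\Phi_n:\HH\to D_n$ converging locally uniformly to a non-constant map; see \cite{Pom92}. First, by the estimates of Koebe and Beurling, every connected set $E\subset D_n$ satisfies
\begin{equation}\label{K}
\diam\Phi_n^{-1}(E)\le C\sqrt{\diam E}.
\end{equation}
In particular, the preimages of tiles are uniformly small. The second fact is Wolff's lemma. For $x\in\R$ and small $\eta$, some semicircle centred at $x$, of radius in $(\eta,\sqrt\eta)$, has an image of length at most $C|\log\eta|^{-1/2}$.

\subsection{Subharmonicity and a Beurling estimate}

Let $D_n$ be discrete rectangles, with functions $H_n$ given by Proposition \ref{rel}. Let $O\Subset U$ be open and $s_n\in[0,1]$. Let $V_n$ be a union of components of $D_n\cap O$ such that $H_n\le s_n$ at the boundary vertices of all tiles contained in $V_n$. Put $G_n=(H_n-s_n)_+$ at the interior vertices of $D_n$ lying in $V_n$, and $G_n=0$ at all other vertices of $O$. Define the \emph{upper limit}
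\[
G(z)=\sup\{\limsup G_n(v_n):v_n\to z\}.
\]
It is upper semicontinuous, with values in $[0,1]$.

\begin{lem}\label{subh}
The function $G$ is subharmonic in $O$.
\end{lem}

\begin{proof}
Suppose not. Then there is a quadratic polynomial $\varphi$, with non-degenerate Hessian and $\Delta\varphi<0$, such that $G-\varphi$ has a strict local maximum at some $z_0$.

We first arrange for a non-zero gradient. Take a small vector $y$ with $\varphi(z_0+y)+\varphi(z_0-y)<2\varphi(z_0)$. The function $G-\varphi(\cdot+y)$ has a local maximum at a point $z$ near $z_0$, where it is at least as large as at $z_0$. If $\nabla\varphi(z_0)\ne0$, then $\nabla\varphi(z+y)\ne0$ for small $y$. If $\nabla\varphi(z_0)=0$ and $\nabla\varphi(z+y)=0$, then $z=z_0-y$, and
\[
\varphi(z_0)-\varphi(z_0+y)\le G(z_0-y)-G(z_0)\le\varphi(z_0-y)-\varphi(z_0),
\]
contrary to the choice of $y$. So $\nabla\varphi(z+y)\ne0$. Also $G(z)>0$, since otherwise $\varphi(\cdot+y)$ would have a local minimum at $z$.

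Choose a subsequence realizing $G(z)$. Apply Proposition \ref{test} at $z$ to the harmonic polynomial $\varphi(\cdot+y)-\frac14\Delta\varphi\,|\cdot-z|^2$. This gives functions $H_{F_n}\to h$ such that $G-h$ has a strict local maximum at $z$. We make the $F_n$ generic by adding constants which tend to zero. The maximum of $G_n-H_{F_n}$ over a small fixed disc is attained at vertices $v_n\to z$, with $G_n(v_n)\to G(z)>0$.

For large $n$, the tiles at $v_n$ lie in $V_n$, and $v_n$ is regular because $H_n(v_n)>s_n$. Every vertex $w$ of these tiles satisfies $G_n(w)\ge H_n(w)-s_n$. The strict form of Lemma \ref{comp} now contradicts the maximality of $v_n$.
\end{proof}

\begin{lem}\label{beur}
Suppose that $O=B(z,r)$ and that $\partial D_n$ contains a path from a point $z_n\to z$ to $\partial O$. Then $G(w)\le C(|w-z|/r)^\nu$, where $C,\nu>0$ are universal.
\end{lem}

\begin{proof}
Take $z=0$ and $\rho<r/3$, and let $M$ be the supremum of $G$ on $B(0,3\rho)$. It suffices to show that $G\le(1-c)M$ on $B(0,\rho)$, and to iterate.

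Split the sequence into four subsequences, according to the side through which the path first leaves $[-\rho,\rho]^2$. We treat the top side. The path then contains a simple crossing from bottom to top of $T=(-2\rho,2\rho)\times(\rho/2,\rho)$, within $\{|\Re w|\le\rho\}$. Apply Lemma \ref{subh} in $T$ to the components of $V_n\cap T$ on the right of this crossing. We get a subharmonic function, bounded by $M$, which vanishes on $\{\Re w<-\rho\}$ and equals $G$ on $\{\Re w>\rho\}$. Hence $G\le(1-c')M$ on a disc of radius $\rho/8$ in the latter part of $T$. As $G$ is subharmonic in $B(0,3\rho)$, the claim follows.
\end{proof}

\subsection{Crossing probabilities}

\begin{prop}\label{cross}
Let $D_n$ be discrete rectangles, and let conformal maps $\Phi_n:\HH\to D_n$ converge locally uniformly to a non-constant map. Suppose that the preimages of the wired arcs converge to $A=[-\infty,0]$ and $I=[x_1,x_2]$, with $0<x_1<x_2<\infty$. Then the probability $p_n$ that these arcs are connected converges to $P(x_1/x_2)$, where
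\[
P(u)=\left(\frac{1-\sqrt u}{1+\sqrt u}\right)^{1/2}.
\]
\end{prop}

\begin{proof}
Pass to a subsequence with $p_n^2\to s$. Let $\bar H$ be the upper limit on $\overline\HH$ of $(H_n)_+\circ\Phi_n$, taken over interior vertices. By Lemma \ref{subh} with $s_n=0$, it is subharmonic in $\HH$.

Let $x\in\R\setminus\{0,x_1,x_2\}$, and let $s_n\in\{0,1,p_n^2\}$ be the value of $H_n$ on the corresponding arc. We claim that $\bar H(x)\le\lim s_n$. Fix a small $r>0$. Wolff's lemma gives images $\sigma_n$ of semicircles around $x$, of radii bounded below, with length at most any prescribed $l<r/2$. Along a subsequence realizing $\bar H(x)$, an endpoint of $\sigma_n$ converges to some $z$. Let $V_n$ be the component of $D_n\cap B(z,r)$ containing $\sigma_n$. By \eqref{K}, if $r$ and $l$ are small, its tiles touch only the arc corresponding to $x$. Lemma \ref{beur} gives
\[
H_n\le s_n+C(l/r)^\nu+o(1)
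\]
on the tiles meeting $\sigma_n$. The maximum principle extends this bound to the part of $D_n$ behind $\sigma_n$. Letting $l\to0$ proves the claim.

It follows that $\bar H\le h:=\omega_A+s\,\omega_I$, where $\omega$ denotes harmonic measure. For $x_1<x<x_2$,
\[
\pi\,\partial_yh(x)=\frac1x-\frac{s\,(x_2-x_1)}{(x-x_1)(x_2-x)} .
\]
This is negative for all such $x$ as soon as
\[
s>\max_{x_1<x<x_2}\frac{(x-x_1)(x_2-x)}{x(x_2-x_1)}=\frac{\sqrt{x_2}-\sqrt{x_1}}{\sqrt{x_2}+\sqrt{x_1}}=P(x_1/x_2)^2 .
\]
Suppose that this inequality holds. Then $h<s$ at the points of $\HH$ close enough to $I$. This includes neighbourhoods of $x_1$ and $x_2$, where the singular term of $\omega_I$ dominates. So there is a crosscut from one open free arc to the other, separating $I$ from $A$, on whose closure $\bar H<s$. But the path of Lemma \ref{up} meets this crosscut, so $\bar H\ge s$ at some point of its closure. This contradiction shows that $\limsup p_n\le P(u)$, where $u=x_1/x_2$.

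We apply the same bound to the dual model. Wiring the two free arcs separately in the dual model amounts to wiring the two primal arcs together. So the dual crossing probability is $(1-p_n)/(1+p_n)$, and its upper limit is at most $P(1-u)$. Writing $\sqrt u=\cos\phi$, we have $P(u)=\tan(\phi/2)$, and hence
\[
P(1-u)=\frac{1-P(u)}{1+P(u)} .
\]
Therefore $\liminf p_n\ge P(u)$.
\end{proof}

Since Proposition \ref{cross} holds along every sequence, it holds uniformly over compact families of non-degenerate conformal maps and marked points. We apply it to discrete rectangles produced in two ways.

\emph{Wiring a crosscut.} In a Dobrushin domain, take a semicircle in the uniformizing coordinate with both ends on the free arc. The primal vertices and edges of the tiles that it meets form a connected graph. This graph contains a simple path $I$ whose ends are joined to the free arc by sides. By \eqref{K}, the path lies within $o(1)$ of the semicircle. Let $\PP^I$ be the measure conditioned on $I$ being open. Between $I$ and the wired arc, it is the measure of a discrete rectangle.

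\emph{Exploring the interface.} Stop the interface when it crosses a side, and remove the half-quads that it has traversed. The component where it continues is again a discrete domain, with the corresponding conditional measure. By \eqref{K}, this domain and its arcs differ from those of the complement of the curve by $o(1)$ in the uniformizing coordinate. So we may compute cross-ratios in the complement of the curve.

\subsection{The driving function}

We return to the Dobrushin domains of Theorem \ref{semb}. By symmetry, assume that the wired arc $A$ corresponds to the negative half-line. Let $W^n$ be the chordal driving function of $\Phi_n^{-1}(\gamma_n)$, and $g_t$ its Loewner maps.

\begin{prop}\label{drive}
The processes $W^n$ converge in law, locally uniformly, to $\sqrt{16/3}$ times a standard Brownian motion.
\end{prop}

\begin{proof}
Fix $T<\infty$ and a small $\eta>0$. Let $\tau_0=0$. Let $\tau_{j+1}$ be the first time after $\tau_j$ at which the curve crosses a side and either $\Delta t\ge\eta^2$ or $|\Delta W|\ge\eta$, the increments being taken from $\tau_j$. As long as $\tau_j\le T$ and $|W^n|\le T$ on $[0,\tau_j]$, the maps $\Phi_n\circ g_{\tau_j}^{-1}(\cdot+W^n_{\tau_j})$ form a precompact family with non-constant limits. By \eqref{K}, the overshoots are uniformly $o(1)$. We claim that, for $n$ large and conditionally on the past,
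\begin{equation}\label{step}
\E[\Delta W]=O(\eta^3),\qquad\E\big[(\Delta W)^2-\tfrac{16}3\Delta t\big]=O(\eta^3).
\end{equation}
Our estimates will be uniform over this family, so we take $j=0$ and write $\tau=\tau_1$, $W=W^n_\tau$.

Fix $x\in\{1,2\}$ and $r=\eta^6$. Wire a path $I$ along the semicircle of radius $r$ centred at $x$. The curve does not come near $I$ before time $\tau$. The conditional probability $\pi_t$ of $\{A\leftrightarrow I\}$, given the curve up to time $t$, is a martingale under $\PP^I$. The map $z\mapsto z+r^2/(z-x)$ sends the semicircle to $[x-2r,x+2r]$. The image of the semicircle under $g_\tau$ lies between semicircles of radii $rg_\tau'(x)(1\pm O(r))$ around $g_\tau(x)$. So Proposition \ref{cross} gives
\[
\pi_0=\sqrt{\frac rx}\,(1+O(r))+o(1),\qquad
\pi_\tau=\sqrt{\frac{r\,g_\tau'(x)}{g_\tau(x)-W}}\,(1+O(r))+o(1).
\]
Hence the bounded variable $M=\big(xg'_\tau(x)/(g_\tau(x)-W)\big)^{1/2}$ has $\E^I[M]=1+O(r)$ for $n$ large.

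Next we remove the conditioning. Let $\gamma$ be a possible interface under $\PP^I$ with $A\not\leftrightarrow I$. Then $I$ lies on the free side of $\gamma$, where the conditional measure has free boundary conditions. Thus $\PP(I\text{ open}\mid\gamma)\le\PP(I\text{ open})$, which means that $\PP^I(\gamma)\le\PP(\gamma)$. So the two laws of the interface differ in total variation by at most $\pi_0=O(\eta^3)$, and $\E[M]=1+O(\eta^3)$.

The Loewner equation gives $g_\tau(x)=x+2\tau/x+O(\eta^3)$ and $g'_\tau(x)=1-2\tau/x^2+O(\eta^3)$. Therefore
\[
M=1+\frac W{2x}+\frac{\frac38W^2-2\tau}{x^2}+O(\eta^3).
\]
Taking $x=1$ and $x=2$ proves \eqref{step}. By the Skorokhod embedding argument of \cite[Section 3.3]{LSW04}, the estimates \eqref{step} for all small $\eta$ imply the stated convergence.
\end{proof}

\subsection{Conclusion: proof of Theorem \ref{semb}}

We have no crossing estimates at microscopic scales, so we avoid tightness arguments and use the following theorem of Sheffield and Sun \cite[Corollary 1.6]{SS12}.

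\begin{quote}
Let $\kappa<8$, and consider random simple curves between two boundary points of $\HH$ which otherwise avoid the boundary. For $z\in\HH$, let $T_z$ be the total radial capacity of a curve seen from $z$, and $W_z$ its radial driving function, held constant after time $T_z$. Suppose that for all $z$ in a countable dense set, $(T_z,W_z)$ converges in law, with the uniform norm on $W_z$, to the corresponding pair for chordal $\SLE_\kappa$. Suppose that the same holds for the reversed curves. Then the curves converge in law to $\SLE_\kappa$ in the uniform metric.
\end{quote}

The reversed interface is again an interface, so it suffices to treat one direction. Fix $z\in\HH$ and a small $\epsilon>0$. Let $\sigma_\epsilon$ be the first time at which $\arg(g_t(z)-W_t)$ leaves $(\epsilon,\pi-\epsilon)$. For $\SLE_{16/3}$, the times $\sigma_\epsilon$ increase to the swallowing time of $z$ as $\epsilon\to0$. They are almost surely continuous functionals of $W$, because the argument is a time-changed non-degenerate diffusion. Up to time $\sigma_\epsilon$, the radial capacity and driving function also depend continuously on $W$. By Proposition \ref{drive}, they converge in law when stopped at $\sigma_\epsilon$.

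It remains to control the rest of $\gamma_n$. Stop it at the first side crossed after $\sigma_\epsilon$, and map the slit domain to the unit disc, sending $z$ to $0$. The radial capacity at this time is tight, so these maps are in a precompact non-degenerate family with probability as close to one as we wish. One of the two boundary arcs now has length $2\epsilon+o(1)$. By duality, assume that it is the wired one.

Take a primal path $I$ along the circle of radius $\sqrt\epsilon$ centred at the tip. If the rest of the curve leaves the disc of radius $2\sqrt\epsilon$ around the tip, then the short arc is connected to $I$. Wiring $I$ increases the probability of this connection. By Proposition \ref{cross}, with $1-u=O(\sqrt\epsilon)$, it is then $O(\epsilon^{1/4})+o(1)$. Outside this event, the rest of the curve changes the radial capacity and driving function by $O(\sqrt\epsilon)$. Letting $n\to\infty$ and then $\epsilon\to0$ verifies the hypothesis of Sheffield and Sun. This proves the first assertion.

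For approximations of a Jordan domain, Rad\'o's theorem \cite[Theorem 2.11]{Pom92} shows that suitably normalized maps $\Phi_n$ converge uniformly on $\overline\HH$. The second assertion follows.\qed

\section{The criterion for the quantum Ising model}\label{chain}

We now prove Theorem \ref{main}. It is clear that (ii) implies (iii).

\subsection{Sufficiency}

Assume (i). Draw the $k$-th primal line at abscissa $s_k$ and the next dual line at $s_k+\alpha_k/2$, where
\[
s_{k+1}-s_k=\tfrac12(\alpha_k+\beta_{k+1})
\]
and $s_k=x_k$ for a site nearest to $0$. For $\epsilon>0$, place vertices at heights $\epsilon\mathbb Z$ on the primal lines and $\epsilon(\mathbb Z+\frac12)$ on the dual lines. Join each vertex to the two nearest vertices on each neighbouring line. The faces are kites, so this is an s-embedding.

Let $\epsilon\to0$ with $n$ fixed. By \eqref{theta} and \eqref{weights}, the horizontal and vertical primal edges satisfy, respectively,
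\[
p_q\sim\frac{\epsilon}{\sqrt{\alpha_k\beta_{k+1}}}=2\mu_k\epsilon,\qquad
1-p_q\sim\frac{\epsilon}{2\sqrt{\alpha_k\beta_k}}=\lambda_k\epsilon .
\]
So the underlying Bernoulli variables converge to the Poisson processes of bridges and death points. The weight $2^{\#\mathrm{clusters}}$ is uniformly integrable, being bounded by a constant times $2^{\#\text{closed vertical edges}}$. Hence, in a discretization of a given semi-discrete domain, the FK configuration converges in law to that of the chain. The same holds for the interface, up to an error of the order of the mesh which depends on how it is drawn.

The origami map is constant on the vertices of each line. As $\epsilon\to0$, its increment from the $k$-th primal line to the next tends to $\frac12(\beta_{k+1}-\alpha_k)$. By (i), the distribution functions of $m_n^\alpha$ and $m_n^\beta$ converge locally uniformly to the identity. So if $\epsilon=\epsilon_n\to0$ fast enough, then $s_k-x_k$, the diameters of the kites and $Q_n$ all tend to zero on compact sets. Theorem \ref{semb} with $\vartheta=0$ gives (ii).\qed

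\subsection{Necessity}

Assume (iii). We first recover the low end of the spectrum from the interfaces, and then recover the two measures from the spectrum.

For a compact interval $J$, consider the Hamiltonian \eqref{ham} restricted to the sites in $J$. Let $\Delta_n(J)$ be the difference between its lowest energies in the odd and even sectors of $\prod_k\sigma_k^{(1)}$. By the Jordan--Wigner transformation \cite{LSM61,Pfe70}, $\Delta_n(J)$ is the smallest singular value of the bidiagonal matrix with entries $2\lambda_k$ at $(k,k)$ and $-2\mu_k$ at $(k,k+1)$.

Let $\rho_n(J,T)$ be the probability of a vertical crossing of $J\times[0,T]$, with free vertical sides and with the top and bottom wired together. Then
\begin{equation}\label{gap}
\lim_{T\to\infty}-\frac1T\log\rho_n(J,T)=\Delta_n(J),\qquad\rho_n(J,T)\ge e^{-T\Delta_n(J)} .
\end{equation}
Indeed, wiring the top and bottom separately changes the probability by a factor of at most $2$. The result is the correlation of the two boundary spins, namely
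\[
\frac{\langle\Psi_-,e^{-T\mathbf H}\Psi_-\rangle}{\langle\Psi_+,e^{-T\mathbf H}\Psi_+\rangle},\qquad\Psi_\pm=|{+}\cdots{+}\rangle\pm|{-}\cdots{-}\rangle .
\]
In the eigenbasis of the $\sigma_k^{(1)}$, the vectors $\Psi_\pm$ have positive entries in their respective sectors. The Perron--Frobenius theorem gives the limit in \eqref{gap}. The inequality follows because $\rho_n(J,\cdot)$ is submultiplicative, by comparison of boundary conditions.

\begin{lem}\label{gaplim}
For every $J$, we have $\Delta_n(J)\to\pi/(2|J|)$. The same holds for the dual chain.
\end{lem}

\begin{proof}
All the estimates below are for $n$ large. Constants may depend on the intervals, but not on $T$.

Let $q_n(J,T)$ be the probability that the top of $J\times[-1,T]$ is connected to $J\times\{0\}$, when the top is wired and the other sides are free. This is the probability that the interface reaches height $0$. By \cite{AK08}, for $0<\kappa<8$ and $r\le1/3$, chordal $\SLE_\kappa$ in $\HH$ hits the half-disc of radius $r$ around $1$ with probability comparable to $r^{8/\kappa-1}$. Here $\kappa=16/3$, and after uniformization the lower part of the rectangle lies between two half-discs with radii comparable to $e^{-\pi T/|J|}$. So, for large $T$, (iii) gives
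\begin{equation}\label{q}
c\,e^{-\pi T/(2|J|)}\le q_n(J,T)\le C\,e^{-\pi T/(2|J|)} .
\end{equation}

Next, take a fixed rectangle with two opposite sides wired and the other two free. The probability of a crossing between the wired sides is bounded below. To see this, extend the rectangle past one wired side, leave only the other one wired, and apply (iii) and the comparison of boundary conditions. The dual argument bounds the probability of no crossing from below.

We now use an argument of \cite[Proposition 2.10]{DGP14}. Divide a rectangle into a middle part and two end parts of fixed dimensions. Let $\PP^0$ be the measure with free boundary conditions, and $\PP^1$ the one with the two ends wired together. For every increasing event $V$ depending on the middle part,
\begin{equation}\label{ends}
\PP^1(V)\le C\,\PP^0(V).
\end{equation}
Indeed, let $B$ be the event that both end parts contain dual crossings between the free sides. The previous paragraph gives $\PP^1(B\mid V)\ge c$, while conditioning on the outermost such crossings gives $\PP^1(V\mid B)\le\PP^0(V)$.

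Apply this in $J\times[-1,T+1]$ to the event $V$ that $J\times[0,T]$ is crossed vertically. Comparison of boundary conditions gives $\PP^0(V)\le q_n(J,T)$ and $q_n(J,T+1)\le\PP^1(V)$. By \eqref{q} and \eqref{ends}, both $\PP^0(V)$ and $\PP^1(V)$ are comparable to $e^{-\pi T/(2|J|)}$. Since $\rho_n(J,T+2)\le\PP^1(V)$, the inequality in \eqref{gap} yields $\liminf\Delta_n(J)\ge\pi/(2|J|)$ when we let $T\to\infty$.

For the other bound, let $J'$ lie in the interior of $J$. By \eqref{ends} in the horizontal direction, $J'\times[0,1]$ is crossed horizontally with probability at least $c$ under the free measure in $J\times[0,1]$. Stack $M$ copies of $J'\times[0,T]$ with overlaps of height $1$, and join their vertical crossings by horizontal crossings of the overlaps. The FKG inequality gives
\[
\rho_n\big(J,M(T-1)+1\big)\ge\big(c\,e^{-\pi T/(2|J'|)}\big)^M\qquad\text{for all }M.
\]
Let $M$, $n$ and $T$ tend to infinity in this order, and then let $J'$ increase to $J$. This gives $\limsup\Delta_n(J)\le\pi/(2|J|)$. The argument applies equally to the dual chain.
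\end{proof}

\begin{proof}[Proof that (iii) implies (i)]
By \eqref{weights}, the inverse of the bidiagonal matrix above has entries $\sqrt{\beta_j\alpha_k}\,\mathbf 1_{j\le k}$. For the dual chain, we obtain the transpose of the matrix $\sqrt{\beta_j\alpha_k}\,\mathbf 1_{j>k}$. Thus Lemma \ref{gaplim} says that the two integral operators
\begin{equation}\label{ops}
L^2(J,m_n^\alpha(dy))\to L^2(J,m_n^\beta(dx))\quad\text{with kernels }\mathbf 1_{x\le y}\text{ and }\mathbf 1_{x>y}
\end{equation}
have norms tending to $2|J|/\pi$.

Each kernel lies between $0$ and $1$, and their sum is the kernel $1$, whose norm is $(m_n^\alpha(J)m_n^\beta(J))^{1/2}$. Hence
\begin{equation}\label{muck}
2|J|/\pi-o(1)\le\big(m_n^\alpha(J)\,m_n^\beta(J)\big)^{1/2}\le4|J|/\pi+o(1).
\end{equation}
With our normalization on $[-1,1]$, this shows that both sequences of measures are locally bounded. Let $m^\alpha,m^\beta$ be vague limits along a subsequence. They satisfy \eqref{muck} without the error terms. It follows that each of them gives an interval a mass comparable to that of any subinterval of one third of its length. So they have no atoms.

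The kernels in \eqref{ops} are therefore continuous almost everywhere for the limit measures. For either operator $K_n$, the traces of all powers of $K_n^*K_n$ converge, and so do the norms. Thus both limit operators have norm exactly $2|J|/\pi$, for every $J$.

Fix $L>0$, put $\omega=\pi/(2L)$, and consider the system
\[
du=\omega\,v\,dm^\beta,\qquad dv=-\omega\,u\,dm^\alpha .
\]
Its solutions are continuous and of locally bounded variation, and its transfer matrices have determinant $1$. On $J=[x,x+L]$, the top singular vectors of the first operator give a non-zero solution with $u(x)=v(x+L)=0$. Those of the second give, after a change of sign, one with $v(x)=u(x+L)=0$. So the transfer matrix across $J$ is antidiagonal. That is, for some continuous non-vanishing function $s$ of locally bounded variation, all solutions satisfy
\[
u(x+L)=s(x)v(x),\qquad v(x+L)=-u(x)/s(x).
\]
Differentiate the first identity and compare the coefficients of $u$ and $v$. This gives $ds=0$ and $dm^\beta(x+L)=s^2dm^\alpha(x)$. The second identity then gives $dm^\alpha(x+L)=s^{-2}dm^\beta(x)$.

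Both measures are therefore $2L$-periodic, for every $L$, so they are multiples of the Lebesgue measure. The two multiples are equal by our normalization, and their product is $1$ by the value of the norms. This proves (i).
\end{proof}

\subsection{Examples}

Fix a single chain, with weights $\alpha_k,\beta_k$. Place its sites at $k/n$ and rescale time by a factor $\tau_n$, which multiplies all the $\lambda_k$ and $\mu_k$ by $\tau_n$. Put $A_n=\sum_{|k|\le n}\alpha_k$ and $B_n=\sum_{|k|\le n}\beta_k$. By Theorem \ref{main}, some choice of $\tau_n$ gives $\SLE_{16/3}$ if and only if both measures
\[
\frac2{A_n}\sum_k\alpha_k\delta_{k/n}\qquad\text{and}\qquad\frac2{B_n}\sum_k\beta_k\delta_{k/n}
\]
converge to the Lebesgue measure. In that case, the admissible choices are $\tau_n\sim\frac12\sqrt{A_nB_n}$. Note that $\beta_{k+1}/\beta_k=(\lambda_k/\mu_k)^2$.

\begin{enumerate}
\item \emph{Periodic and Sturmian chains.} The criterion holds when $\alpha$ and $\beta$ each have a finite positive Ces\`aro mean, the same in both directions. This covers periodic chains with $\prod\lambda_k=\prod\mu_k$ over a period. It also covers $\lambda_k=1$ and $\mu_k=e^{t(\{k\omega\}-\{(k+1)\omega\})}$, where $t\ne0$, $\omega$ is irrational and $\{\cdot\}$ is the fractional part. Here $\beta_k=e^{2t\{k\omega\}}$ and $\tau_n\sim n\sinh(t)/(2t)$. The Fibonacci chain is the case where $\omega$ is the golden ratio.

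\item \emph{Correlated disorder.} Let $\lambda_k=\mu_k$ be independent and identically distributed. Then $\beta_k=1$ and $\alpha_k=1/(4\lambda_k^2)$. By the law of large numbers, the interfaces almost surely converge to $\SLE_{16/3}$ for some $\tau_n$ proportional to $n$ if and only if $\E[\lambda_0^{-2}]<\infty$.

\item \emph{Large fluctuations.} Suppose that the $\lambda_k$ are bounded above, so that $\alpha_k\beta_k\ge c$. The criterion forces $A_{2n}/A_n\to2$ and $B_{2n}/B_n\to2$. Hence $\beta_k$ and $1/\beta_k$ are at most $k^{1+o(1)}$, and
\[
\sum_{0\le j<k}\log(\lambda_j/\mu_j)=O(\log k).
\]
So if these sums fluctuate like a positive power of $k$, no rescaling of time gives $\SLE_{16/3}$ in all domains, in agreement with Luck's prediction.
\end{enumerate}

\end{document}
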